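\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\title{Ground state energy and free energy \\ of a Bose gas of hard spheres near close packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study hard-sphere bosons of diameter $\fa$ in three dimensions, in the thermodynamic limit, at densities $\rho=\sqrt2\,(\fa+d)^{-3}$ close to the maximal one. We prove that the ground state energy per particle is $\kappa d^{-2}$, up to a relative error bounded by a power of $d/\fa$, and we identify $\kappa$ through the Dirichlet eigenvalues of explicit polytopes. This establishes the double pole at close packing predicted by London. We determine the free energy with the same precision, uniformly in the temperature. In the classical limit, the result gives the Salsburg--Wood equation of state for the infinite system. No crystalline structure is assumed.
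\end{abstract}

\section{Introduction and Main Result}

The gas of hard spheres is the simplest model of helium. Up to scaling, its ground state energy per particle $e(\rho)$ depends only on $\rho\fa^3$, where $\rho$ is the density and $\fa$ the diameter of the spheres. For small values of this parameter, the expansion
\[ e(\rho)=4\pi\rho\fa\Big[1+\frac{128}{15\sqrt\pi}(\rho\fa^3)^{1/2}+\dots\Big] \]
of \cite{LHY} is now a theorem. The first term was established in \cite{Dy,LY}. An upper bound with an error of the size of the second term was found in \cite{BCGOPS}, which is the starting point of this work. The second term itself was obtained from below in \cite{FS} and from above in \cite{BBCOS}. Bose--Einstein condensation at small fixed density is proven in the recent preprints \cite{O1,O2}. All these results use that collisions are rare.

Much less is known at high density, where simulations show that the gas freezes \cite{KLV}. The density cannot exceed $\sqrt2\,\fa^{-3}$ \cite{H1}. We write
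\[ \rho=\frac{\sqrt2}{(\fa+d)^3},\qquad \delta=d/\fa , \]
so that $d$ is the gap between neighbouring spheres in a uniformly expanded close packing. London \cite{Lo} predicted, by confining each particle to a cage, that
\begin{equation}\label{eq:London} e(\rho)\simeq \kappa\, d^{-2}\qquad\text{as }\delta\to0 . \end{equation}
This double pole is used to describe compressed quantum solids and to construct approximate equations of state, with various proposals for $\kappa$; see \cite{C,SLCB}. The classical counterpart of \eqref{eq:London} is the equation of state $p\simeq\rho T/\delta$. It was derived by Salsburg and Wood \cite{SW} for a fixed number of spheres near a stable packing, where the accessible configurations form approximately a polytope \cite{SS}. Bounds on the classical pressure were studied in \cite{F}, and the polytopes of different close packings were compared in \cite{RS}.

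These arguments do not yield \eqref{eq:London}, or its classical version, when the thermodynamic limit is taken first. The excess volume is then extensive, and it can be collected in vacancies, dislocations or grain boundaries. Moreover, there are infinitely many close packings. To our knowledge, even a lower bound of the order $d^{-2}$ has not been proven without assuming a lattice. In this paper we prove \eqref{eq:London} with the sharp constant, together with its extension to all temperatures.

Let $\Lambda$ be the torus of side $L$, and let $\Omega_N\subset\Lambda^N$ be the set on which all mutual distances exceed $\fa$. We denote by $H_N$ the operator $\sum_{j}-\Delta_{x_j}$, with Dirichlet boundary conditions, on the symmetric functions in $L^2(\Omega_N)$. For an operator $A$ we set $F(A)=-T\log\Tr e^{-A/T}$ if $T>0$, and $F(A)=\inf\operatorname{spec}A$ if $T=0$. We write $f(\rho,T)$ for any limit point of $F(H_N)/N$ as $N,L\to\infty$ with $N/|\Lambda|=\rho$, and $e(\rho)=f(\rho,0)$.

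\begin{theorem}\label{thm:main}
Let $\varphi:[0,\infty)\to\bR$ be the function defined in \eqref{eq:varphi} below. There exists $C>0$ such that
\begin{equation}\label{eq:main} \big|f(\rho,T)-d^{-2}\varphi(Td^2)\big|\le C\,(d^{-2}+T)\,\delta^{1/300} \end{equation}
for all $\delta>0$ small enough and all $T\ge0$. In particular,
\[ e(\rho)=\frac{\kappa}{d^2}\Big[1+\mathcal O(\delta^{1/300})\Big],\qquad \kappa=\varphi(0)\in[5.68,\,4\pi^2]. \]
The same statements, with the same function $\varphi$, hold for spinless fermions.
\end{theorem}

To state two consequences, let $\mathsf s(\rho)=\lim N^{-1}\log(|\Omega_N|/N!)$ be the classical configurational entropy per particle. It is concave in $v=1/\rho$ \cite{R}, and the classical pressure is $p=T\,\partial\mathsf s/\partial v$ (either one-sided derivative). For $X\in\Omega_N$, let $\nu(X)$ be the number of vacancies, defined as the largest number of spheres that can be added to $X$.

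\begin{cor}\label{cor}
For $\delta$ small enough, the following holds.
\begin{itemize}
\item[(i)] With the constant $\mathsf s_0$ defined in \eqref{eq:s0},
\[ \mathsf s(\rho)=3\log d+\mathsf s_0+\mathcal O(\delta^{1/300}),\qquad p=\frac{\rho T}{\delta}\Big[1+\mathcal O(\delta^{1/600})\Big]. \]
\item[(ii)] In the Gibbs state of $H_N$ at any temperature, and in any ground state, the concentration of vacancies $\langle\nu\rangle/N$ and the fraction of particles with momentum zero are at most $C\delta^{1+1/300}$ in the thermodynamic limit.
\end{itemize}
\end{cor}

Vacancies thus take up a vanishing share of the excess volume. We do not prove crystalline long-range order, nor that the condensate vanishes exactly, as Penrose and Onsager \cite{PO} argued for a solid. We also do not decide which close packing is optimal, and the exponent $1/300$ is not sharp. The lower bound uses two published, computer-assisted results from the proofs of the Kepler conjecture; they are stated in Section \ref{sec:geo}.

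\section{The Polytope Model}

From now on $\fa=1$, so that $d=\delta$ and $1/\rho=v_0(1+\delta)^3$ with $v_0=2^{-1/2}$. The constants $C,c>0$ are independent of all parameters. For $T=0$, all entropy terms below are absent and the arguments apply to lowest eigenvalues.

Let $e_1=(1,0,0)$, $e_2=(1/2,\sqrt3/2,0)$ and $h=\sqrt{2/3}$. A \emph{stacking} is a sequence $\sigma:\bZ\to\{0,1,2\}$ with $\sigma_{k+1}\ne\sigma_k$. Its \emph{sites} are the points
\[ ie_1+je_2+\sigma_k(e_1+e_2)/3+(0,0,kh),\qquad (i,j,k)\in\bZ^3 , \]
and $k$ labels the layers. Isometric images of these sets are called \emph{Barlow packings}. A \emph{bond} is a pair $b=\{y,y'\}$ of sites at distance one. We use the following elementary facts. The indices of the two ends of a bond differ by at most one in each coordinate. Other pairs of sites have distance at least $\sqrt2$, and every point of space lies within $1/\sqrt2$ of a site. The bonds are the edges of a tiling by regular tetrahedra and octahedra, and each bond belongs to two tiles of either kind. The twelve neighbours $y'$ of a site $y$ satisfy
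\begin{equation}\label{eq:star} \sum_{y'}(y'-y)=0,\qquad \sum_{y'}(y'-y)\otimes(y'-y)=4\cdot\mathbf 1 . \end{equation}

For a displacement field $u$, the linearized change of the length of a bond is
\[ (Du)_b=(y'-y)\cdot(u_{y'}-u_y). \]
For $n\ge2$, let $Q$ be the \emph{block} of the $M=(n-1)^3$ sites with indices in $\{1,\dots,n-1\}^3$. Given real numbers $\gamma_b$, which play the role of gaps, we define
\[ \cP_\sigma(\gamma)=\big\{u\in(\bR^3)^Q:\ \gamma_b+(Du)_b>0\text{ for all bonds $b$ meeting }Q\big\}, \]
where $u=0$ outside $Q$. We set $\Phi_\sigma(\gamma,T)=F(-\Delta)$, with $-\Delta$ the Dirichlet Laplacian on $\cP_\sigma(\gamma)$, and $\Phi_\sigma=+\infty$ if the polytope is empty.

Two bonds in the slab $0\le k\le n$ belong to the same \emph{class} if they are parallel and either both are horizontal or both join the same two layers. We call $\gamma$ \emph{layered} if it is positive and constant on classes. It then has three horizontal values $s^i$ and, for $0\le k<n$, three values $t^i_k$ between the layers $k$ and $k+1$. Its mean is
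\[ [\gamma]=\frac16\sum_{i=1}^3\Big(s^i+\frac1n\sum_{k=0}^{n-1}t_k^i\Big). \]
For $g>0$ let
\[ \psi_n(g,T)=M^{-1}\inf\big\{\Phi_\sigma(\gamma,T):\ \sigma\text{ a stacking},\ \gamma\text{ layered},\ [\gamma]=g\big\}, \]
and let $\phi_n(\cdot,T)$ be the convex envelope of $\psi_n(\cdot,T)$. By scaling, $\phi_n(g,T)=g^{-2}\phi_n(1,Tg^2)$. We will show that the limit
\begin{equation}\label{eq:varphi} \varphi(\tau)=\lim_{n\to\infty}\phi_n(1,\tau) \end{equation}
exists. At $T=0$ we have $\phi_n=\psi_n=\kappa_ng^{-2}$. Hence $\kappa=\lim\kappa_n$ is the lowest Dirichlet eigenvalue per site of the polytopes with mean gap one. We abbreviate
\[ \cE=\delta^{-2}+T,\qquad S(g)=3T\log(1+g\sqrt T). \]

\begin{lemma}\label{lm:poly}
\begin{itemize}
\item[(a)] $\Phi_\sigma(\gamma,T)$ is convex and non-increasing in $\gamma$.
\item[(b)] If $\gamma$ is layered and $u\in\cP_\sigma(\gamma)$, then $|u_y|\le Cn^5[\gamma]$. Moreover, $5.68\,(1-1/n)^6\le\kappa_n\le4\pi^2$ and
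\begin{equation}\label{eq:apriori} cg^{-2}-CT\le\phi_n(g,T)+S(g)\le\psi_n(g,T)+S(g)\le C(g^{-2}+T). \end{equation}
\item[(c)] Let $-P$ be the slope of a supporting line of $\phi_n(\cdot,T)$ at $\delta$. Then $c\,\cE\le P\delta\le C\cE$. The point $(\delta,\phi_n(\delta,T))$ is a convex combination of two points $(g_i,\psi_n(g_i,T))$ with $g_i\le C\delta$ and $g_i^{-2}\le C\cE$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The polytope grows with $\gamma$, and $\cP_\sigma(\lambda\gamma+(1-\lambda)\gamma')\supset\lambda\cP_\sigma(\gamma)+(1-\lambda)\cP_\sigma(\gamma')$. By Brascamp and Lieb \cite[Section 6]{BL}, the Dirichlet heat trace is log-concave, and the lowest eigenvalue convex, under Minkowski combinations of domains.

(b) Let $g=[\gamma]$ and $g_b=\gamma_b+(Du)_b$. By \eqref{eq:star}, summing over the bonds meeting $Q$,
\begin{equation}\label{eq:sum} \sum_bg_b=\sum_b\gamma_b\le6n^3g . \end{equation}
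So $|(Du)_b|\le6n^3g$ on the polytope. Summing along horizontal lines bounds the horizontal components of $u$ by $Cn^4g$. Going from layer to layer then bounds the vertical ones by $Cn^5g$.

If $\Psi$ is normalized on $(0,\infty)$ and vanishes at $0$, then $\|\Psi'\|^2\ge A\langle\Psi,x\Psi\rangle^{-2}$. Here $A=4|a_1|^3/27>5.68/3$, with $a_1$ the first zero of the Airy function; this follows from $-\partial^2+\lambda x\ge|a_1|\lambda^{2/3}$. We use \eqref{eq:star} to write $-\Delta_{u_y}$ as one quarter of the sum of the second derivatives along the twelve bonds, and apply the Airy inequality in each direction. With \eqref{eq:sum} and convexity, the lowest eigenvalue satisfies
\[ \lambda_1\ge\frac A4\sum_{y\in Q}\sum_{b\ni y}\langle g_b\rangle^{-2}\ge3AM(1-1/n)^6g^{-2}. \]
The $3M$ numbers $g_b$ on the downward bonds of the sites of $Q$ are affine coordinates for $u$. Their Jacobian is block triangular, with determinant $\pm2^{-M/2}$. Hence \eqref{eq:sum} gives $|\cP_\sigma(\gamma)|\le2^{M/2}(6n^3g)^{3M}/(3M)!\le(Cg)^{3M}$. The estimate
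\[ \Tr e^{\Delta/T}\le e^{-\lambda_1/2T}(T/2\pi)^{3M/2}|\cP_\sigma(\gamma)| \]
now yields $\psi_n\ge cg^{-2}-CT-S(g)$. The right side is convex in $g$, so it also bounds $\phi_n$.

For $\gamma\equiv g$, the polytope contains a product of balls of radius $g/2$, so that $\kappa_n\le4\pi^2$. A ball of radius $r$ contains a cube of side $r$. Keeping the lowest $\lceil r\sqrt T\rceil$ modes in each direction, we find for the ball
\begin{equation}\label{eq:ball} F(-\Delta)\le C(r^{-2}+T)-S(r). \end{equation}
This completes the proof of \eqref{eq:apriori}.

(c) By convexity and \eqref{eq:apriori}, $P\delta/2\le\phi_n(\delta/2,T)-\phi_n(\delta,T)\le C\cE$. For $K>1$, similarly,
\[ (K-1)P\delta\ge(c-CK^{-2})\delta^{-2}-2CT+3T\log\frac{1+K\delta\sqrt T}{1+\delta\sqrt T}. \]
For a large fixed $K$ this is at least $c'\cE$: the first term dominates if $T\delta^2\le c/8C$, and the last term dominates otherwise. The function $\psi_n(\cdot,T)$ is continuous, being a minimum of finitely many convex functions. Moreover, $\psi_n(g,T)+Pg$ diverges at $0$ and grows linearly at infinity. So its minimum is $\phi_n(\delta,T)+P\delta$, and $\delta$ lies between two (possibly equal) minimizers $g_1,g_2$. By \eqref{eq:apriori} they satisfy $cg_i^{-2}+S(\delta)-S(g_i)+Pg_i\le C\cE$, which implies the claimed bounds.
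\end{proof}

In the next two propositions, $\delta$ is small enough, $T\ge0$ is arbitrary, $P$ is as in Lemma \ref{lm:poly}(c), and $n$ is an integer with
\begin{equation}\label{eq:n} \delta^{-1/200}\le n\le\delta^{-1/100}. \end{equation}

\begin{prop}\label{prop:up}
For bosons and for spinless fermions,
\[ \limsup_{\substack{N,L\to\infty:\\ N/|\Lambda|=\rho}}\frac{F(H_N)}{N}\le\phi_n(\delta,T)+C\cE n^{-1/3}. \]
\end{prop}

\begin{prop}\label{prop:low}
For bosons, with $\nu$ acting by multiplication,
\[ \liminf_{\substack{N,L\to\infty:\\ N/|\Lambda|=\rho}}\frac{F(H_N-P\nu/3)}{N}\ge\phi_n(\delta,T)-C\cE\,\frac{\log n}{n}. \]
\end{prop}

Since $\nu\ge0$, the two propositions give $|f(\rho,T)-\phi_n(\delta,T)|\le C\cE n^{-1/3}$. The same holds for fermions, whose partition function is bounded by the bosonic one because the heat kernel is non-negative. If $n$ is large and $n\le n'\le n^2$, both $n$ and $n'$ satisfy \eqref{eq:n} with $\delta=n^{-200}$. By scaling, $|\phi_n(1,\tau)-\phi_{n'}(1,\tau)|\le C(1+\tau)n^{-1/3}$. Summing along $n,n^2,n^4,\dots$, we see that the limit \eqref{eq:varphi} exists and that
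\begin{equation}\label{eq:rate} |\phi_n(1,\tau)-\varphi(\tau)|\le C(1+\tau)n^{-1/3}. \end{equation}
The choice $n=\lfloor\delta^{-1/100}\rfloor$, together with Lemma \ref{lm:poly}(b), proves Theorem \ref{thm:main}.

\medskip

The main work is the lower bound. In Section \ref{sec:geo} we show that every configuration is close to a Barlow packing in most cubes of an intermediate size, and that the excess volume controls the sum of the gaps with the \emph{sharp} constant. Sharpness matters, because defects with concentration of order $\delta$ change the available volume at leading order. In Section \ref{sec:low} we freeze a thin skeleton of particles in each ordered cube. The remaining blocks produce a convex function of the gaps, and averaging over horizontal translations reduces arbitrary gaps to layered ones. Such averaging is familiar from the homogenization of convex energies \cite{Mc}. The rigidity of tetrahedra and octahedra has been used in a similar way for classical crystallization in \cite{FT}.

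\section{Proof of Proposition \ref{prop:up}}

Let $\eta=n^{-1/3}$. Fix a stacking $\sigma$ and a layered $\gamma$ whose mean $g$ satisfies $g\le C\delta$ and $g^{-2}\le C\cE$. We repeat the slab $0\le k\le n$, together with $\gamma$, by the translation that maps the site with index $(0,0,0)$ to the one with index $(0,0,n)$. The result is a Barlow packing. This translation, $ne_1$ and $ne_2$ generate copies of the block $Q$, no two of which are joined by a bond. The other sites form the \emph{skeleton}; their fraction is at most $3/n$.

On the layer $k$, let $w_y=By^\parallel+z_k$, where $y^\parallel$ is the horizontal part of $y$, $B$ is a symmetric $2\times2$ matrix and $z_k\in\bR^3$. We choose $B$ and the differences $z_{k+1}-z_k$ so that $Dw=\gamma+\eta g$. This is possible because the three horizontal values determine $B$, and the three upward bonds at a site are linearly independent. The Lipschitz constant of $w$ is at most $Cng$.

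Let $h\tau_k$ be the vertical component of $z_{k+1}-z_k$, and let $\bar\tau$ be the mean of the $\tau_k$. The three horizontal values of $Dw$ add up to $\frac32\operatorname{tr}B$, and the three values above the layer $k$ add up to $\frac12\operatorname{tr}B+2\tau_k$. Therefore $\operatorname{tr}B+\bar\tau=3(1+\eta)g$. By the inequality between the geometric and arithmetic means, the volume per point of the set $\{y+w_y\}$ is
\begin{equation}\label{eq:vol} v_0\det(\mathbf 1+B)(1+\bar\tau)\le v_0\big(1+(1+\eta)g\big)^3 . \end{equation}

We place the particles at $x_y=y+w_y+u_y$, where $u\in\cP_\sigma(\gamma)$ on each block and $|u_y|<\eta g/2$ on the skeleton. For every bond,
\[ |x_{y'}-x_y|\ge(y'-y)\cdot(x_{y'}-x_y)=1+\gamma_b+\eta g+(Du)_b>1 . \]
Other pairs do not overlap either, since their sites have distance at least $\sqrt2$ and $n^5g\ll1$; see Lemma \ref{lm:poly}(b). These configurations form a product domain whose images under permutations are disjoint. Both symmetrization and antisymmetrization therefore embed its Dirichlet form into that of $H_N$.

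By \eqref{eq:ball}, a skeleton particle has free energy at most $C\eta^{-2}\cE-S(g)$. By \eqref{eq:apriori}, this is at most $M^{-1}\Phi_\sigma(\gamma,T)+C\eta^{-2}\cE$. The free energy per particle of the product domain is thus bounded by
\[ M^{-1}\Phi_\sigma(\gamma,T)+Cn^{-1}\eta^{-2}\cE=M^{-1}\Phi_\sigma(\gamma,T)+C\eta\cE . \]

We now apply Lemma \ref{lm:poly}(c) at $\delta'=(1-2\eta)\delta$, obtaining $g_1,g_2$ with weights $\lambda_1,\lambda_2$. We put $\lambda_iN+o(N)$ particles into a crystal as above, with mean gap $g_i$ and nearly optimal $\sigma,\gamma$, using only complete blocks. By \eqref{eq:vol}, the two crystals need the volume
\[ Nv_0\big(1+3(1+\eta)\delta'+C\delta^2\big)+o(N), \]
which is smaller than $|\Lambda|$ by an amount of order $N$, because $\delta\ll\eta$. So they fit into disjoint parts of the torus, and the remaining $o(N)$ particles can be put into separate unit balls. By the min-max principle,
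\[ \limsup F(H_N)/N\le\phi_n(\delta',T)+C\eta\cE\le\phi_n(\delta,T)+C\eta\cE , \]
where the last step uses the bound on the slope at $\delta'$. This proves Prop.~\ref{prop:up}.

\section{Packings of Nearly Maximal Density}\label{sec:geo}

A \emph{packing} is a set with mutual distances at least one. It is \emph{saturated} if no point can be added. We identify a packing $X\subset\Lambda$ with its periodic extension and call $\cV(X)=|\Lambda|-v_0|X|$ its excess volume. Divide $\Lambda$ into cubes with side between $\ell$ and $2\ell$, where $100\le\ell\le cL$. The \emph{depth} of a point or bond in a cube is its distance from the boundary of the cube.

\begin{prop}\label{prop:geo}
Let $X\subset\Lambda$ be a packing.
\begin{itemize}
\item[(i)] Let $0<\theta\le c\ell^{-2}$. For all but $C\cV(X)/\theta$ cubes, there is a Barlow packing whose sites in the cube all lie within $C\ell^2\theta$ of $X$.
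\item[(ii)] Suppose that for some of the cubes we are given a Barlow packing and, for each of its sites $y$ of depth at least $1$, a point $x_y\in X$ with $|x_y-y|\le\eps\le c$. Then
\[ \cV(X)\ge v_0\,\nu(X)+\frac{v_0}2(1-C\eps)\sum_{\{y,y'\}}\big(|x_{y'}-x_y|-1\big), \]
where the sum runs over the bonds of depth at least $20$ in these cubes.
\end{itemize}
\end{pr op}

We need two results on saturated periodic packings, which we state for spheres of diameter one. The twelve neighbours of a site of a Barlow packing form one of two configurations, the \emph{fcc arrangement} (a cuboctahedron) and the \emph{hcp arrangement}.

\medskip

\noindent\textbf{(H1)} (Hales and Ferguson, \cite[Section 1.1]{H1}.) Each point $x\in X$ has a decomposition star, which consists of the relative positions of the nearby points and finitely many combinatorial data. The stars lie in a compact space, on which there is a continuous function $\mathcal D\ge0$ (a positive multiple of the maximal score minus the score) such that $\cV(X)\ge\sum_x\mathcal D(x)$. It vanishes only if the points within distance $1.255$ of the centre form an fcc or hcp arrangement.

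\medskip

Fix a small $\eps_0>0$, to be chosen in Lemma \ref{lm:rigid}. We call $x$ \emph{regular} if exactly twelve other points, its \emph{neighbours}, lie within distance $6/5$, and if they are within $\eps_0$ of an fcc or hcp arrangement around $x$. All other points then have distance at least $1.4$ from $x$. By (H1) and compactness,
\begin{equation}\label{eq:irr} \#\{x\in X:\ x\text{ is not regular}\}\le C\cV(X). \end{equation}

\noindent\textbf{(H2)} (Hales \cite[Chapter 6]{H2}, building on Marchal \cite{Ma}; formally verified in \cite{Fly}.) Up to null sets, $X$ partitions space into Rogers simplices and also into Marchal cells. The vertices of a cell are the points of $X$ in it; there are at most four, and any two span an edge. Each cell is convex or contained in a Rogers simplex. The solid angles of the cells at a point of $X$ add up to $4\pi$. Their dihedral angles along a segment of length less than $\sqrt2$ between two points of $X$ add up to $2\pi$. A triangle in $X$ with circumradius less than $1/\sqrt2$ is a face of a tetrahedral cell and a union of faces of Rogers simplices.

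Let $\mathsf L(t)=(1.26-t)_+/0.26$. With explicit constants $m_1\approx1.012$ and $m_2\approx0.0254$ satisfying $m_1-12m_2=v_0$, set
\begin{equation}\label{eq:Gamma} \Gamma(K)=|K|-\frac{m_1}{4\pi}\sum_{\text{vertices }x}\operatorname{sol}(K,x)+\frac{m_2}{\pi}\sum_{\text{edges }e}\operatorname{dih}(K,e)\,\mathsf L(|e|). \end{equation}
Then $\Gamma(K)\ge0$ for every cell with no edge of length in $[1.23,1.33]$. The sum of $\Gamma$ over the other cells in $\Lambda$ is non-negative (the cell-cluster inequality). Finally, $\sum_{x'\ne x}\mathsf L(|x-x'|)\le12$ for all $x\in X$ (the local annulus inequality).

\medskip

Summing \eqref{eq:Gamma} over all cells gives the identity
\begin{equation}\label{eq:id} \cV(X)=\sum_K\Gamma(K)+m_2\sum_{x\in X}\Big(12-\sum_{x'\ne x}\mathsf L(|x-x'|)\Big). \end{equation}

The next lemma turns local regularity into order on a large ball. Its first step is a finite version of the classical argument in \cite[Section 1.3]{H2}. We write $B_R$ for the ball of radius $R$ around the origin.

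\begin{lemma}\label{lm:rigid}
Let $X$ be saturated, $R\ge30$ and $R^2\theta\le c$. Suppose that every point of $X\cap B_{CR}$ is regular and has all its neighbours within distance $1+\theta$. Then there is a Barlow packing whose sites in $B_R$ lie within $CR^2\theta$ of $X$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $Y$ be a packing that meets $B_2$, such that every point of $Y\cap B_{1000R}$ has an exact fcc or hcp arrangement. We claim that $Y$ agrees with a Barlow packing in $B_R$.

In an hcp arrangement, the six vertices on the equatorial mirror plane are the only ones at which two triangular faces share an edge, and this edge lies in the plane. The fcc arrangement has no such vertex. The property is symmetric in the two ends of a bond, since it says that one of their common neighbours touches two others. Hence the equatorial neighbours of an hcp point are hcp points with the same plane. If $B_{20R}$ contains an hcp point, its plane therefore carries a triangular layer across $B_{999R}$. Otherwise, take a point in $B_2$ and a planar hexagon in its arrangement. By the central symmetry of the fcc arrangement, the hexagon extends to a triangular layer across $B_{19R}$.

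An inner point of a triangular layer has three neighbours on each side, lying over alternate triangles. Two triangles with a common edge cannot both be covered on the same side. So the adjacent layers are again triangular, with a radius smaller by at most $2$. Iterating, we find that $Y$ contains all sites of a Barlow packing in $B_{R+1}$. These leave no room for other points in $B_R$.

\emph{Step 2.} Let $z\in B_{2000R}$. By compactness and Step 1 with radius $30$, the set $X\cap(z+B_{20})$ is an arbitrarily small perturbation of a piece of a Barlow packing, provided $\eps_0$ is small enough. The regular tetrahedron and octahedron are infinitesimally rigid. By the inverse function theorem, their small perturbations are determined up to isometry by the edge lengths, and depend smoothly on them. We fix $\eps_0$ so that this applies. Fitting the tiles successively along common faces, we obtain a map $\iota_z$ from $X\cap(z+B_{10})$ into a Barlow packing with $|\iota_z(x)-x|\le C\theta$.

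\emph{Step 3.} Squared distances in a Barlow packing belong to $\frac13\bZ$. For $|z-z'|\le2$ and small $\theta$, the maps $\iota_z$ and $\iota_{z'}$ therefore assign the same mutual distances to the points of their common domain. There is thus a unique isometry $I_{zz'}$ with $\iota_z=I_{zz'}\circ\iota_{z'}$ on that domain, and it moves $z+B_{10}$ by at most $C\theta$. Uniqueness gives $I_{zz'}I_{z'z''}=I_{zz''}$ for three nearby points. Since a ball is simply connected, $\iota_0$ continues to a single map $\iota$ on $X\cap B_{2000R}$, which near each $z$ equals $\iota_z$ followed by an isometry.

Along a radius we compose at most $CR$ isometries. Each rotates by at most $C\theta$ and moves a point of the ball by at most $C\theta$. Hence $|\iota(x)-x|\le CR^2\theta$. In particular, the image of $\iota$ is a packing, and Step 1 applies to it.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:geo}]
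Adding $\nu(X)$ points gives a saturated packing $X'$ with
\[ \cV(X)=v_0\,\nu(X)+\cV(X'),\qquad \cV(X')\ge0 . \]

(i) Call a point of $X'$ flawed if it has been added, or is not regular, or has a neighbour at distance greater than $1+\theta$. A regular point of the last kind contributes at least $c\theta$ to \eqref{eq:id}. Together with \eqref{eq:irr}, this bounds the number of flawed points by $C\cV(X)/\theta$. Lemma \ref{lm:rigid} applies to every cube with no flawed point within distance $C\ell$, and each flawed point excludes a bounded number of cubes.

(ii) In the given cubes, $X'$ has no points of depth at least $3$ other than the $x_y$. Consider a tile that contains a bond of depth at least $20$, and let $K$ be the perturbed tetrahedron or octahedron with vertices $x_y$. Its faces have circumradius close to $1/\sqrt3$. By (H2), no face meets the interior of a convex cell or of a Rogers simplex. Hence $K$ is a union of Marchal cells.

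The edges of these cells have length close to $1$ or to $\sqrt2$. So each of the cells has $\Gamma\ge0$, and the long edges do not contribute to \eqref{eq:Gamma}. Since volumes and angles are additive, the sum of their $\Gamma$'s equals $\Gamma(K)$, defined by the same formula \eqref{eq:Gamma}.

The quantity $\Gamma(K)$ is a smooth function of the edge lengths $1+g_e$ of $K$, where $0\le g_e\le2\eps$. It vanishes on regular tiles, by \eqref{eq:id} for the fcc lattice. The symmetry group of a tile is transitive on its edges, so
\[ \Gamma(K)=c_K\sum_eg_e+\mathcal O\Big(\sum_eg_e^2\Big),\qquad c_K\in\{c_{\rm tet},c_{\rm oct}\}. \]
We apply (H2) and \eqref{eq:id} to the fcc lattice dilated by $1+g$, which has two tetrahedra and one octahedron per point. To first order in $g$, this shows that $c_{\rm tet},c_{\rm oct}\ge0$ and
\[ 2c_{\rm tet}+2c_{\rm oct}+\frac{2m_2}{0.26}=\frac{v_0}2 . \]

In \eqref{eq:id} for $X'$, we keep only the tiles above and their vertices. By (H2), the omitted terms have a non-negative sum. Each bond of depth at least $20$ receives a coefficient at least $v_0/2-C\eps$ in front of its $g_e$. Any other edge of these tiles receives at least $2m_2/0.26-C\eps\ge0$. This proves (ii).
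\end{proof}

\section{Proof of Proposition \ref{prop:low}}\label{sec:low}

Let $\mu=\phi_n(\delta,T)+P\delta$. By the definition of $P$,
\begin{equation}\label{eq:support} \Phi_\sigma(\gamma,T)\ge M\big(\mu-P[\gamma]\big) \end{equation}
for every stacking $\sigma$ and every layered $\gamma$. Particles that we discard will have free energy $-S(1)$. Since $S(1)\le S(\delta)+3T\log(1/\delta)$, Lemma \ref{lm:poly} and \eqref{eq:n} give
\begin{equation}\label{eq:discard} -S(1)\ge\mu-C\cE\log n . \end{equation}
With a sufficiently large constant $C_0$, we choose
\[ \ell=n^8,\qquad\theta=n\ell^3\delta,\qquad r=C_0\ell^2\theta,\qquad\eps=C_0\ell r=C_0^2n^{49}\delta . \]
By \eqref{eq:n}, we have $\eps^2\le C\delta/n^2$. Throughout, $\cV=Nv_0((1+\delta)^3-1)$.

\medskip

We first localize in configuration space. For each cube we choose finitely many Barlow packings, such that any Barlow packing is within $r/2$ of one of them near the cube. There are $3^{C\ell}$ relevant stackings, and $(C\ell/r)^6$ isometries suffice, so we need at most $e^{C_0\ell}$ packings. We denote by $Y$ the set of sites of depth at least $1$ of such a packing. The function
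\[ q_Y(X)=\max_{y\in Y}\operatorname{dist}(y,X) \]
is symmetric and $1$-Lipschitz on $\Lambda^N$. By Prop.~\ref{prop:geo}(i), for every $X\in\Omega_N$ we have $\min_Yq_Y(X)\le r$ in all but $CN/(n\ell^3)$ cubes.

For each cube, let
\[ \zeta_Y=\big(e^{-q_Y/r}-e^{-C_0\ell}\big)_+,\qquad \zeta_0=\min\big\{1,\ (r^{-1}\min\nolimits_Yq_Y-1)_+\big\}. \]
The vector $\zeta=(\zeta_0,(\zeta_Y)_Y)$ satisfies $|\zeta|\ge c$ and $|\nabla\zeta|^2\le r^{-2}(3+2|\zeta|^2)$. Therefore $\xi=\zeta/|\zeta|$ is a quadratic partition of unity with $|\nabla\xi|^2\le Cr^{-2}$. We take the product of these partitions over all cubes. Its members $\xi_\alpha$ are indexed by the choice $\alpha$ of a set $Y$, or of the symbol $0$, in each cube. There are at most $e^{CN/\ell^2}$ such choices. Let $H_\alpha$ be the Dirichlet restriction of $H_N$ to $\{\xi_\alpha>0\}$. The IMS formula and the min-max principle give
\begin{equation}\label{eq:IMS}
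\begin{split}
F(H_N-P\nu/3)&\ge\min_\alpha F(H_\alpha-P\nu/3)-CN\big(\ell^{-3}r^{-2}+T\ell^{-2}\big)\\
&\ge\min_\alpha F(H_\alpha-P\nu/3)-CN\cE/n .
\end{split}
\end{equation}

Fix $\alpha$ such that $\{\xi_\alpha>0\}$ meets $\Omega_N$. On this set, each site $y$ of each selected $Y$ has a unique particle $x_y=y+u_y$ with $|u_y|<\eps$. The other $N'$ particles lie in cubes with symbol $0$ or have depth less than $3$, so $N'\le CN/n$. Symmetric wave functions on this set are unitarily equivalent to functions of the labelled variables $u_y$ and of $N'$ bosonic variables.

Let $\cB_Y$ be the set of bonds of $Y$ of depth at least $20$, and put
\[ g_b(u)=(Du)_b+2\eps^2 . \]
For a unit vector $e$ we have $1+e\cdot z\le|e+z|\le1+e\cdot z+|z|^2/2$. Hence
\[ g_b(u)-2\eps^2\le|x_{y'}-x_y|-1\le g_b(u). \]
In particular, $g_b(u)>0$. Moreover, Prop.~\ref{prop:geo}(ii) and $\eps^2\le C\delta/n^2$ imply
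\begin{equation}\label{eq:budget} 2\nu+\sum_Y\sum_{b\in\cB_Y}g_b(u)\le6N\delta\,(1+C/n). \end{equation}
Let $h_Y$ be the Dirichlet Laplacian on the set of all $u\in(\bR^3)^Y$ with $|u_y|<\eps$ for $y\in Y$ and $g_b(u)>0$ for $b\in\cB_Y$.

\begin{lemma}\label{lm:cube}
There is a constant $C_1$ such that, with $P'=(1+C_1/n)P/6$,
\[ F\Big(h_Y+P'\sum_{b\in\cB_Y}g_b\Big)\ge|Y|\Big(\mu-C\cE\,\frac{\log n}n\Big). \]
\end{lemma}

Assume the lemma for the moment. By \eqref{eq:budget},
\[ H_\alpha-P\nu/3\ge H_\alpha+P'\sum_Y\sum_{b\in\cB_Y}g_b-NP\delta-CN\cE/n . \]
We drop all constraints except those defining the operators $h_Y$. The system then splits into the cubes and a free gas of $N'$ bosons on $\Lambda$. For $0<z\le1/2$, the partition function of the free gas is at most
\[ z^{-N'}\exp\big(2z\Tr e^{\Delta/T}\big)\le z^{-N'}\exp\big(CzN(1+\sqrt T)^3\big). \]
We take $z=(2n)^{-1}(1+\sqrt T)^{-3}$. By \eqref{eq:discard}, its free energy is at least $N'\mu-CN\cE n^{-1}\log n$. Adding the bounds of Lemma \ref{lm:cube}, we obtain
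\[ F(H_\alpha-P\nu/3)\ge N\big(\mu-P\delta-C\cE n^{-1}\log n\big). \]
With \eqref{eq:IMS} and the definition of $\mu$, this proves Prop.~\ref{prop:low}.

\begin{proof}[Proof of Lemma \ref{lm:cube}]
Let $\omega$ be the Gibbs state of the operator in the lemma. We write $\langle\cdot\rangle$ for expectations in $\omega$, and
\[ \mathcal F=\Tr h_Y\omega+T\Tr\omega\log\omega,\qquad\bar g_b=\langle g_b\rangle>0,\qquad G=\sum_{b\in\cB_Y}\bar g_b . \]
We have to bound $\mathcal F+P'G$ from below. Indices and horizontal directions refer to the packing $Y$.

\emph{Step 1: freezing a skeleton.} For a site $y$ of depth at least $\ell/n$, let $Q_y$ be the block whose indices are those of $y$ plus $\{1,\dots,n-1\}^3$. Let $\Phi_y$ be the corresponding function $\Phi_\sigma(\cdot,T)$. Take a set $J$ of such sites whose indices are congruent modulo $n$. The blocks $Q_y$, $y\in J$, are disjoint and not joined by bonds. We split $u=(u',u'')$, where $u'$ lives on these blocks and $u''$ on the remaining $m=|Y|-M|J|$ sites.

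A change of $u'$ only translates the polytopes associated with the gaps $g(u)$. Hence $W=\sum_{y\in J}\Phi_y(g(u))$ depends on $u''$ alone, and it is bounded below. For fixed $u''$, the allowed values of $u'$ lie in a translate of the product of these polytopes. So, for any $\lambda<\infty$, the operator $-\Delta_{u'}-\min\{W,\lambda\}$ has partition function at most one. The Golden--Thompson inequality, applied to $-\Delta_{u''}$ and this fibred operator, gives
\[ \Tr e^{-(h_Y-\min\{W,\lambda\})/T}\le\big[(T/4\pi)^{3/2}\,4\pi\eps^3/3\big]^m\le e^{mS(1)/T}. \]
We use the Gibbs variational principle, let $\lambda\to\infty$, and apply Jensen's inequality with Lemma \ref{lm:poly}(a). The result is
\[ \mathcal F\ge\sum_{y\in J}\Phi_y(\bar g)-\big(|Y|-M|J|\big)S(1). \]

Let $0\le\chi\le1$ have Lipschitz constant $n/\ell$, vanish outside the cube and at depth at most $\ell/n$, and equal one at depth at least $2\ell/n$. We choose the residue class uniformly at random and include each of its sites $y$ in $J$ with probability $\chi(y)$. Averaging, we find
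\begin{equation}\label{eq:step1} \mathcal F\ge n^{-3}\sum_y\chi(y)\Phi_y(\bar g)-\bar m\,S(1),\qquad \bar m=|Y|-\frac M{n^3}\sum_y\chi(y)\le\frac{C|Y|}n . \end{equation}

\emph{Step 2: removing a rotation.} We claim that, for a suitable antisymmetric matrix $A$, the field $w_y=\langle u_y\rangle+2\eps^2y-Ay$ satisfies $Dw=\bar g$ and
\begin{equation}\label{eq:korn} \sum_{\{y,y'\}}|w_{y'}-w_y|\le C\ell^{1/2}G , \end{equation}
where the sum runs over the bonds of depth at least $30$. The identity holds for every such $A$. To prove the estimate, we cut each octahedron into four tetrahedra along a diagonal and interpolate $w$ linearly. By infinitesimal rigidity, the symmetrized gradient on a tile is bounded by $C$ times the sum of $\bar g$ over its edges. Its $L^{6/5}$ norm on the cube of points of depth at least $25$ is therefore at most $CG$. Korn's inequality in $L^{6/5}$, which is scale invariant, provides $A$ with $\|\nabla w\|_{6/5}\le CG$ on that cube. H\"older's inequality gives \eqref{eq:korn}.

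\emph{Step 3: horizontal averaging.} Fix a site $y_k$ in each layer $k$, and let $z$ run over the horizontal lattice. If $Z_k=\sum_z\chi(y_k+z)$ is positive, we define, for sites $y$ within distance $Cn$ of $y_k$,
\[ w^k_y=Z_k^{-1}\sum_z\chi(y_k+z)\,w_{y+z}. \]
The blocks $Q_{y_k+z}$ are translates of each other. By convexity,
\begin{equation}\label{eq:jensen} \sum_z\chi(y_k+z)\,\Phi_{y_k+z}(\bar g)\ge Z_k\,\Phi_{y_k}(Dw^k). \end{equation}

Let $R_k$ be the part of the sum in \eqref{eq:korn} that comes from the slab of layers $k,\dots,k+n$. For a bond $\{y,y'\}$ in this slab and a horizontal lattice vector $e$ of length one, summation by parts gives
\[ \big|w^k_{y'+e}-w^k_{y+e}-w^k_{y'}+w^k_y\big|\le\frac{nR_k}{\ell Z_k}. \]
This bounds the change of $Dw^k$ when $\{y,y'\}$ is translated by $e$. It also bounds the change when the horizontal bond $\{y,y+e\}$ is moved to $\{y',y'+e\}$. Any two bonds of the same class near $Q_{y_k}$ are connected by $Cn$ moves of these two kinds. Let $\gamma^k$ be the layered function whose value on a class is the maximum of $Dw^k$ over its bonds within distance $10n$ of $y_k$. On these bonds,
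\begin{equation}\label{eq:layered} Dw^k\le\gamma^k\le Dw^k+\frac{Cn^2R_k}{\ell Z_k}. \end{equation}

Let $G_j$ be the sum of $\bar g$ over the bonds of $\cB_Y$ that lie in the layer $j$ or join it to the layer $j+1$. Since $\chi\le1$, the number $Z_k(Dw^k)_b$ is at most the sum of $\bar g$ over the horizontal translates of $b$ in $\cB_Y$. Thus \eqref{eq:layered} implies
\[ 6Z_k[\gamma^k]\le\frac1n\sum_{j=k}^{k+n-1}G_j+\frac{Cn^2R_k}\ell . \]
By \eqref{eq:korn}, $\sum_kR_k\le Cn\ell^{1/2}G$. As $\ell=n^8$, we conclude that
\begin{equation}\label{eq:mean} 6\sum_kZ_k[\gamma^k]\le(1+C_1/n)\,G . \end{equation}

Finally, we insert \eqref{eq:jensen} into \eqref{eq:step1}. We replace $Dw^k$ by $\gamma^k$, using that $\Phi_{y_k}$ is non-increasing, and apply \eqref{eq:support} and \eqref{eq:mean}. This gives
\[ \mathcal F\ge\frac M{n^3}\sum_kZ_k\big(\mu-P[\gamma^k]\big)-\bar m\,S(1)\ge(|Y|-\bar m)\mu-\bar m\,S(1)-P'G . \]
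The lemma follows from \eqref{eq:discard} and the bound on $\bar m$.
\end{proof}

\section{Proof of Corollary \ref{cor}}

(i) At fixed $\rho$, we have
\begin{equation}\label{eq:classical} \lim_{T\to\infty}\Big[-\frac{f(\rho,T)}T-\frac32\log\frac T{4\pi}\Big]=\mathsf s(\rho). \end{equation}
Indeed, by the Golden--Thompson inequality, $N!\Tr e^{-H_N/T}$ is at most the integral over $\Omega_N$ of the permanent of the free heat kernel. The permanent is bounded by the product of the row sums. On $\Omega_N$ each row sum is $(T/4\pi)^{3/2}(1+o(1))$ as $T\to\infty$, uniformly in $N$. This gives one inequality. For the other, fill $\Lambda$ with large Dirichlet boxes separated by unit corridors and use Weyl's law in one box; then let the size of the boxes tend to infinity.

Let $\mathsf s_n$ be the supremum of $M^{-1}\log|\cP_\sigma(\gamma)|$ over all stackings and all layered $\gamma$ with mean one. The Dirichlet heat kernel is bounded by the free one, so
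\[ \psi_n(g,\tau)\ge-\tau\Big(\frac32\log\frac\tau{4\pi}+3\log g+\mathsf s_n\Big). \]
The right side is convex in $g$ and therefore also bounds $\phi_n$. Together with Weyl's law, this shows that $-\phi_n(1,\tau)/\tau-\frac32\log(\tau/4\pi)\to\mathsf s_n$ as $\tau\to\infty$. By \eqref{eq:rate}, the limit
\begin{equation}\label{eq:s0} \mathsf s_0=\lim_{n\to\infty}\mathsf s_n=\lim_{\tau\to\infty}\Big[-\frac{\varphi(\tau)}\tau-\frac32\log\frac\tau{4\pi}\Big] \end{equation}
exists. Dividing \eqref{eq:main} by $T$ and using \eqref{eq:classical}, we obtain the expansion of $\mathsf s$. Since $\mathsf s$ is concave in $v=v_0(1+\delta)^3$, its one-sided derivatives lie between the difference quotients with increments $\pm\delta^{1+1/600}$. This gives the formula for $p$.

(ii) By the variational principle, $P\langle\nu\rangle/3\le F(H_N)-F(H_N-P\nu/3)$. We apply Prop.~\ref{prop:up} and Prop.~\ref{prop:low} with $n=\lfloor\delta^{-1/100}\rfloor$. Since $P\ge c\,\cE/\delta$, we find $\limsup\langle\nu\rangle/N\le C\delta^{1+1/300}$.

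For $X\in\Omega_N$, the positions available to $x_1$ when $x_2,\dots,x_N$ are fixed are covered by the unit balls around $x_1$ and around $\nu(X)$ saturating points. By the Cauchy--Schwarz inequality, as in \cite{PO}, the fraction of particles with momentum zero in a normalized state $\Psi$ is
\[ \frac1{|\Lambda|}\int\Big|\int\Psi\,dx_1\Big|^2dx_2\dots dx_N\le\frac{4\pi}{3|\Lambda|}\,\langle\Psi,(\nu+1)\Psi\rangle . \]
The bound extends to mixed states by linearity, and (ii) follows.

\end{document}
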